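\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[definition]{Remark}
\newenvironment{bew}{\begin{proof}[\bfseries Proof:]}{\end{proof}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\essosc}{ess\,osc}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}

\title{Optimal continuity estimates in drift-diffusion equations\\ with arbitrary monotone nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

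\begin{document}
\maketitle

\begin{abstract}
\noindent
We consider bounded, possibly sign-changing weak solutions of
\[
u_t=\Delta\Phi(u)+\nabla\cdot\big(a(x,t)u\big)+b(x,t,u)
\]
with $a$ and $b$ in subcritical Lebesgue classes. For every nondecreasing Lipschitz function $\Phi$ we obtain an explicit interior modulus of continuity for $\Phi(u)$. It is of H\"older type as soon as $\Phi$ is power-like on average over the scales. It is never worse than $|\ln r|^{-2/(N-2)}$ for $N\geq3$ and $\exp(-c|\ln r|^{1/2})$ for $N=2$, and both bounds are optimal. For each member of a large class of convex $\Phi$ we construct a solution attaining our modulus, which gives a necessary and sufficient condition for H\"older regularity in that class. Finally, continuity of $\Phi(u)$ holds for all nondecreasing $\Phi\in C^{0,\gamma}$ if and only if $\gamma\geq1-\frac2N$.
\end{abstract}

\section{Introduction}
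Cell populations which avoid crowding while following a chemical signal are commonly described by equations of the form
\begin{equation}\label{eq:main}
u_t=\Delta\Phi(u)+\nabla\cdot\big(a(x,t)u\big)+b(x,t,u)\quad\text{in }\Omega_T:=\Omega\times(0,T),
\end{equation}
where $\Omega\subset\R^N$ is a domain and $\Phi$ is nondecreasing. The drift usually comes from a second equation, and little more than its integrability is known. We will assume throughout that
\begin{equation}\label{eq:ab}
\begin{gathered}
a\in L^{2q_1}\big((0,T);L^{2q_2}(\Omega;\R^N)\big),\qquad |b(x,t,\xi)|\leq\hat b(x,t),\quad \hat b\in L^{q_1}\big((0,T);L^{q_2}(\Omega)\big),\\
\text{where } b \text{ is measurable},\quad q_1,q_2>1\quad\text{and}\quad\tfrac2{q_1}+\tfrac N{q_2}=2-N\kappa\ \text{ with }\kappa\in(0,\tfrac2N).
\end{gathered}
\end{equation}
The same equation governs phase transitions, with enthalpy $u$ and temperature $w:=\Phi(u)$. Our question is how regular $w$ is, and how the answer depends on $\Phi$.\smallskip

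\textbf{Power-like diffusion.} For $\Phi(\xi)=\xi^m$, H\"older continuity goes back to \cite{DF}, and drifts as in \eqref{eq:ab} were treated in \cite{HZ}. Nonlinearities comparable to powers are covered by \cite{PV,HM}. Our starting point is the result of Black \cite[Theorem 1.3]{B}. It asserts local H\"older continuity of $w$ for bounded nonnegative solutions, provided that $\Phi\in C^0([0,\infty))\cap C^2((0,\infty))$ is convex with $\Phi(0)=0$, $\Phi'>0$ on $(0,\infty)$ and
\begin{equation}\label{eq:black}
\xi\Phi''(\xi)\leq C\Phi'(\xi)\quad\text{for small }\xi>0.
\end{equation}
This leaves open whether convexity and \eqref{eq:black} are needed, and what remains true without them.\smallskip

\textbf{General monotone diffusion.} If $\Phi$ has a single degeneracy, as in the Stefan problem, then $w$ is continuous \cite{CE,DB,S,Z}. For the one-phase problem, Caffarelli and Friedman \cite{CF} obtained the moduli $|\ln r|^{-\sigma}$ with any $\sigma<\frac2{N-2}$ if $N\geq3$, and $2^{-|\ln r|^\sigma}$ with any $\sigma<\frac12$ if $N=2$. For two phases and $N\geq3$, the modulus $|\ln r|^{-2/(N+2)}$ was derived in \cite{BKU} and conjectured there to be optimal. Better moduli for $N\leq2$ are due to Liao \cite{L}. An arbitrary nondecreasing Lipschitz $\Phi$ corresponds to an arbitrary coercive maximal monotone graph $\Phi^{-1}$. In this generality DiBenedetto and Vespri \cite{DV} proved continuity, without an explicit modulus. Gianazza and Liao \cite{GL} obtained a sixfold iterated logarithm for graphs with several separated jumps, which improves to the two-phase modulus after localization, and they point out the problem of finding an optimal one. More general graphs are studied in the sequels to that paper. Most of these works admit quasilinear principal parts, whereas we rely on the Laplacian.\smallskip

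\textbf{Idea of the proof.} We first treat smooth solutions without lower-order terms. The usual measure-theoretic alternatives are replaced by a trivial one: the time average of $w$ at a single point is far either from the supremum or from the infimum of $w$. Aleksandrov's reflection, used for the porous medium equation in \cite{CVW}, extends this information to a thin tube. The tube then feeds a radial comparison solution at a rate given by its capacity, and a mass balance improves one of the bounds on $u$ (Section~\ref{sec3}). An exponentially weighted primitive of $\Phi$ adds up these gains without loss (Section~\ref{sec4}). Drift and source are restored by a single perturbation step (Section~\ref{sec5}), and Section~\ref{sec6} contains the extremal solutions. Radial comparison functions already appear in \cite{DV}, and retention of mass is the key to the recent critical regularity theory for doubly nonlinear equations in \cite{CHKL}.

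Unless stated otherwise, $I$ is a compact interval and $\Phi:I\to\R$ is continuous and nondecreasing. The following concept includes the bounded solutions of \cite{B}.

\begin{definition}
A measurable function $u:\Omega_T\to I$ is a weak solution of \eqref{eq:main} if $w=\Phi(u)$ belongs to $L^2_{loc}\big((0,T);W^{1,2}_{loc}(\Omega)\big)$ and \eqref{eq:main} holds in the sense of distributions.
\end{definition}

\textbf{Main results.} Let $\Phi$ be Lipschitz. For $\mu\in\R$ and $s>0$ we put
\[
J(\mu,s):=\{\xi\in I:|\Phi(\xi)-\mu|\leq s\},\qquad m(\mu,s):=1+\frac{|J(\mu,s)|}{s}\,\Lip\big(\Phi|_{J(\mu,s)}\big).
\]
Thus $m$ compares the steepest slope of $\Phi$ near the level $\mu$ with its mean slope there. We further set
\[
h(m):=\begin{cases}1,&N=1,\\ 1+\ln m,&N=2,\\ m^{\frac{N-2}2},&N\geq3,\end{cases}
\qquad\qquad E(\omega):=\sup_{\mu\in\R}\int_\omega^1h\big(m(\mu,s)\big)\frac{\dd s}{s}.
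\]

\begin{theorem}\label{theo:1}
Let $\Phi:I\to\R$ be nondecreasing and Lipschitz, assume \eqref{eq:ab}, and let $\Sigma=\Omega'\times[t_*,T)$ with $\Omega'\Subset\Omega$ and $t_*>0$. There are $C=C(N,q_1,q_2,I,\Lip\Phi)$ and $c>0$, the latter also depending on $\Sigma$, $\Omega$ and the norms of $a$ and $\hat b$, with the following property. For every weak solution of \eqref{eq:main}, $w=\Phi(u)$ has a continuous representative, and for all $\omega\in(0,\frac12]$ and $(x,t),(x',t')\in\Sigma$,
\[
|w(x,t)-w(x',t')|\leq\omega\qquad\text{whenever}\qquad |x-x'|+|t-t'|^{\frac12}\leq c\,e^{-CE(\omega)}.
\]
\end{theorem}

Since always $m(\mu,s)\leq1+|I|\Lip\Phi/s$, we read off two consequences.

\begin{corollary}\label{cor}
i) If $E(\omega)=O(\ln\frac1\omega)$ as $\omega\to0$, then $w$ is locally H\"older continuous, with an exponent independent of $a$, $b$ and $\Sigma$. If in addition $\Phi$ has a H\"older continuous inverse, the same holds for $u$.\\
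ii) For every nondecreasing Lipschitz $\Phi$, the function $w$ is locally H\"older continuous if $N=1$, and has the local modulus of continuity
\[
C\exp\big(-c|\ln r|^{\frac12}\big)\quad\text{if }N=2,\qquad\qquad C|\ln r|^{-\frac2{N-2}}\quad\text{if }N\geq3 .
\]
\end{corollary}

For instance, $m$ is bounded for every nondecreasing polynomial, however many degeneracies it has.

To discuss sharpness we consider convex $\Phi:[0,\infty)\to[0,\infty)$ with $\Phi(0)=0$ and $\Phi\not\equiv0$, which are of class $C^2$ on $\{\Phi>0\}$ and satisfy
\begin{equation}\label{eq:CP}
\Phi\Phi''\leq K(\Phi')^2\quad\text{on }\{0<\Phi\leq1\}
\end{equation}
for some $K>0$. Conditions of this type go back to \cite{CP}. For $s>0$ we write
\[
\beta(s):=\Phi^{-1}(s),\qquad m_\Phi(s):=\frac{\xi\Phi'(\xi)}{\Phi(\xi)}\bigg|_{\xi=\beta(s)}\geq1,\qquad E_\Phi(\omega):=\int_\omega^1h\big(m_\Phi(s)\big)\frac{\dd s}s .
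\]

\begin{theorem}\label{theo:2}
Let $\Phi$ be as just described.\\
i) Theorem~\ref{theo:1} holds for bounded nonnegative weak solutions with $E_\Phi$ in place of $E$, and with constants depending on $\Phi$.\\
ii) Let $N\geq2$ and $\liminf_{s\to0}m_\Phi(s)>1$. Then there are $t_0,c,C>0$ and a bounded nonnegative weak solution of $u_t=\Delta\Phi(u)$ in $B_2\times(0,\infty)$ such that for all $\omega\in(0,1)$ and $x\in B_2$,
\[
w(0,t_0)=0\qquad\text{and}\qquad w(x,t_0)\geq\omega\quad\text{whenever }|x|\geq Ce^{-cE_\Phi(\omega)}.
\]
iii) Under the assumptions of ii), $\Phi(u)$ is locally H\"older continuous for all bounded nonnegative weak solutions of all equations \eqref{eq:main}--\eqref{eq:ab} if and only if
\begin{equation}\label{eq:iff}
\limsup_{\omega\to0}\ \frac1{\ln\frac1\omega}\int_\omega^1h\big(m_\Phi(s)\big)\frac{\dd s}s<\infty .
\end{equation}
\end{theorem}

\begin{remark}
i) Condition \eqref{eq:black} implies \eqref{eq:CP}, because $\Phi\leq\xi\Phi'$, and upon integration it shows that $m_\Phi$ is bounded on $(0,1]$. So part i) contains \cite[Theorem 1.3]{B}.

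ii) For $\Phi(\xi)=(\xi-1)_+$ we have $m_\Phi(s)=1+\frac1s$. Hence both logarithmic moduli in Corollary~\ref{cor} are optimal up to the constants. For this particular $\Phi$ the lower bound agrees with the known melting rates of ice balls \cite{HV,KW}.

iii) Let $\Phi(\xi)=e^{-1/\xi}$ near $0$. This is compatible with all hypotheses of \cite{B} except \eqref{eq:black}, and $m_\Phi(s)=\ln\frac1s$ for small $s$. The exact modulus is $\exp(-c|\ln r|^{2/N})$ for $N\geq3$ and $\exp(-c|\ln r|/\ln|\ln r|)$ for $N=2$. In particular, \eqref{eq:black} cannot simply be dropped.

iv) Let $M\geq2$ be any smooth function on $\R$ with $|(\ln M)'|\leq\frac14$ and $M=2$ on $(-\infty,0]$. Then $\ln\beta(e^{-\tau})=-\int_0^\tau\frac1M$ defines a $\Phi$ as in Theorem~\ref{theo:2} with $m_\Phi(e^{-\tau})=M(\tau)$. Let $M=2$ except for bumps of height $n$ and width comparable to $\ln n$, $n\geq3$. If the gaps between the bumps have length $n^N$, then \eqref{eq:iff} holds although \eqref{eq:black} fails. If the gaps are as long as the bumps, then \eqref{eq:iff} fails for $N\geq2$ although $\Phi^{-1}$ is H\"older continuous.
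\end{remark}

Our last result determines how far the Lipschitz condition can be relaxed on the H\"older scale.

\begin{theorem}\label{theo:3}
Let $\gamma\in(0,1]$. If $\gamma\geq1-\frac2N$, $\Phi\in C^{0,\gamma}(I)$ is nondecreasing and \eqref{eq:ab} holds, then $\Phi(u)$ has a continuous representative for every weak solution of \eqref{eq:main}. If $\gamma<1-\frac2N$, this fails for some strictly increasing $\Phi\in C^{0,\gamma}([0,1])$, even with $a=0$ and $b=0$.
\end{theorem}

The same threshold arises formally at $p=2$ from the critical curve $q=\frac{N(p-1)}{N-p}$ found in \cite{CHKL} for $\partial_t(|u|^{q-1}u)=\Delta_pu$, $p>2$. The counterexamples there are self-similar, as is ours.

Two limitations should be noted. All our statements are interior ones, so the boundary theorem of \cite{B} is not addressed. Moreover, necessity of the condition in Corollary~\ref{cor}~i) is proved only for the class in Theorem~\ref{theo:2}~ii), and we do not claim it for every $\Phi$.

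\section{Notation and standard tools}\label{sec2}
We write $Q_r:=B_r\times(-r^2,0]$, denote the norm of $L^p_tL^q_x$ by $\|\cdot\|_{p,q}$, and identify radial functions with functions of $|x|$. The letters $c,C$ stand for positive constants which may change from line to line.

Clearly $m(\mu,s)\leq\lambda m(\mu,\lambda s)$ and $h(\lambda m)\leq C(\lambda,N)h(m)$ for $\lambda\geq1$. Consequently, for $s>0$ and $\omega\in(0,\frac12]$,
\begin{equation}\label{eq:Eprop}
h\big(m(\mu,s)\big)\leq C\int_s^{2s}h\big(m(\mu,s')\big)\frac{\dd s'}{s'},\qquad E(\omega)\geq\ln\tfrac1\omega,\qquad E(\tfrac\omega6)\leq CE(\omega).
\end{equation}

We call $\phi\in C^\infty(\R)$ \emph{regular} if $\phi'$ lies between two positive constants. A \emph{classical} solution is one which is smooth on the closed cylinder in question. For regular $\phi$, the Cauchy--Dirichlet problem for $z_t=\Delta\phi(z)+f$ in a ball or an annulus has a unique classical solution if the data are smooth and compatible \cite[Chapter V]{LSU}.

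We use the comparison principle in the following form. Let $y,z$ be smooth on a bounded closed cylinder, with $y\leq z$ on its parabolic boundary and $y_t-\Delta\phi(y)\leq z_t-\Delta\phi(z)$ wherever $y>z$. Then $y\leq z$. This is the linear maximum principle, since $\phi(y)-\phi(z)=\alpha\cdot(y-z)$ with a smooth $\alpha>0$.

We also need the embedding \cite[Chapter II, \S3]{LSU}
\begin{equation}\label{eq:emb}
\|v\|_{p_1,p_2}^2\leq C\Big(\esssup_t\int_{B_1}v^2+\iint_{Q_1}|\nabla v|^2\Big)\qquad\text{if }p_1,p_2\in(2,\infty),\ \ \tfrac2{p_1}+\tfrac N{p_2}=\tfrac N2,
\end{equation}
valid for $v$ vanishing on the lateral boundary of $Q_1$.

To regularize $\Phi$, extend it by constants outside $I$, let $\xi_0$ be the midpoint of $I$, and set
\[
\Phi_\eps(\xi):=(\Phi*\eta_\delta)(\xi)+\eps(\xi-\xi_0),\qquad\eps\in(0,1).
\]
Here $\eta_\delta$ is a standard mollifier, and $\delta=\delta(\eps)\leq\eps$ is so small that $\Phi_\eps(I)\supset\Phi(I)$. Each $\Phi_\eps$ is regular, and $\Phi_\eps\to\Phi$ uniformly on $I$.

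\begin{definition}
Let $\omega\in(0,\frac12]$. A radius $\varrho\in(0,\omega]$ is admissible for $\omega$ if, for all sufficiently small $\eps$, every classical solution $u:\overline{Q_1}\to I$ of $u_t=\Delta\Phi_\eps(u)$ satisfies $\osc_{Q_\varrho}\Phi_\eps(u)\leq\omega$.
\end{definition}

\section{Gaining positivity by reflection and mass balance}\label{sec3}
In this section $N\geq2$, $\phi$ is regular with $\phi(0)=0$, and all constants depend on $N$ only. We first pass from a single point to a thin tube.

\begin{lemma}\label{lem:tube}
There are $c_0,C_0>0$ such that every classical solution of $z_t=\Delta\phi(z)$ in $\overline{B_{5R}}\times[t_1,t_2]$ with $0\leq z\leq m$ satisfies
\[
\int_{t_1}^{t_2}\min_{\overline{B_R}}\phi\big(z(\cdot,t)\big)\dd t\geq c_0\int_{t_1}^{t_2}\phi\big(z(0,t)\big)\dd t-C_0mR^2 .
\]
\end{lemma}

\begin{bew}
A bar denotes spherical means. The function $V:=\int_{t_1}^{t_2}\phi(z)\dd t$ satisfies $|\Delta V|\leq m$, so
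\begin{equation}\label{eq:t1}
\bar V(R)\geq V(0)-\tfrac{1}{2N}mR^2.
\end{equation}
Let $\chi:[t_1,t_2]\to[0,1]$ be smooth and vanish near $t_1$. Let $y$ solve $y_t=\Delta\phi(y)$ in the annulus $R<|x|<5R$, with zero initial data, $y=0$ on $\partial B_{5R}$ and $\phi(y)=\chi\phi(z)$ on $\partial B_R$. Then $0\leq y\leq z$ by comparison. The function $Y:=\int_{t_1}^{t_2}\phi(y)\dd t$ satisfies $\Delta Y=y(\cdot,t_2)\leq m$. Hence $\bar Y+\frac m{2N}(25R^2-|x|^2)$ is nonnegative and superharmonic in the annulus, and comparison with a radial harmonic function gives
\begin{equation}\label{eq:t2}
\bar Y(3R)\geq c_0\bar Y(R)-CmR^2 .
\end{equation}

Now fix points with $|x|\leq R$ and $|x'|=3R$, and let $p\mapsto p^*$ be the reflection which exchanges them. The distance of its hyperplane from the origin is
\[
\frac{|x'|^2-|x|^2}{2|x'-x|}\geq\frac{|x'|-|x|}2\geq R.
\]
So the cap $U:=\{p\in B_{5R}:|p-x'|<|p-x|\}$ lies in the annulus, and its mirror image lies in $B_{5R}$. We compare $y(p,t)$ with the solution $z(p^*,t)$ in $U$. On the hyperplane we have $p^*=p$ and $y\leq z$. On the rest of the parabolic boundary $y$ vanishes. It follows that $y(x',t)\leq z(x,t)$.

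As $x$ and $x'$ were arbitrary, $\int_{t_1}^{t_2}\min_{\overline{B_R}}\phi(z)\dd t\geq\bar Y(3R)$. When $\chi\nearrow1$ we have $\bar Y(R)\to\bar V(R)$, and the claim follows from \eqref{eq:t1} and \eqref{eq:t2}.
\end{bew}

The next lemma turns this into a pointwise bound which persists up to the final time. We put
\[
\Gamma(\rho):=\int_\rho^1r^{1-N}\dd r\geq\ln\tfrac1\rho,\qquad\rho\in(0,1].
\]

\begin{lemma}\label{lem:gain}
There are $c_*,c\in(0,\frac14)$ with the following property. Let $z$ be a classical solution of $z_t=\Delta\phi(z)$ in $\overline{B_1}\times[-\theta,0]$ with $0\leq z\leq m$, $\phi(z)\leq1$ and
\[
\frac2\theta\int_{-\theta}^{-\theta/2}\phi\big(z(0,t)\big)\dd t\geq\frac14 .
\]
Suppose that $R\in(0,\frac15]$ and $\sigma>0$ satisfy
\begin{equation}\label{eq:cond}
\sigma\Gamma(R)=c_*,\qquad mR^2\leq c_*\theta,\qquad\sigma\theta\leq c_*\int_{B_1\setminus B_R}\phi^{-1}\big(c_*\sigma\Gamma(|x|)\big)\dd x .
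\end{equation}
Then there is $\rho\in(0,1)$ such that $z\geq c\sigma\theta/\rho$ in $\overline{B_{\rho/4}}\times[-c\rho^N\theta,0]$.
\end{lemma}

\begin{bew}
\emph{Step 1: A radial solution below $z$.} Let $c_1:=\frac{c_0}{32}$. If $c_*$ is small, Lemma~\ref{lem:tube} gives $\int_{-\theta}^{-\theta/2}\min_{\overline{B_R}}\phi(z)\dd t\geq2c_1\theta$. Since $\phi(z)\leq1$, the open set
\[
\mathcal T:=\Big\{t\in(-\theta,-\tfrac\theta2):\min_{\overline{B_R}}\phi\big(z(\cdot,t)\big)>c_1\Big\}
\]
has measure larger than $c_1\theta$. Pick $\chi\in C_0^\infty(\mathcal T)$ with $0\leq\chi\leq1$ and $\int\chi=c_1\theta$. Fix a radially nonincreasing $\eta_1\in C_0^\infty(B_1)$ with $\int\eta_1=a_N:=|\partial B_1|$, and let $\eta:=R^{-N}\eta_1(\cdot/R)$. Let $\zeta$ solve
\[
\zeta_t=\Delta\phi(\zeta)+\sigma\chi(t)\eta(x)\quad\text{in }B_1\times(-\theta,0]
\]
with zero initial and boundary data. Then $\zeta$ is nonnegative and radial. Comparison with its reflections in hyperplanes missing the origin shows that it is nonincreasing in $|x|$.

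The solution of $-\Delta G=\eta$ in $B_1$ with zero boundary values satisfies $0\leq-G'(r)\leq\min\{r^{1-N},CrR^{-N}\}$. Hence $G\leq\Gamma$ and $G\leq C\Gamma(R)$. Since $\phi^{-1}(\sigma G)$ is a stationary supersolution, for small $c_*$ we obtain
\begin{equation}\label{eq:zup}
\phi(\zeta)\leq\sigma\Gamma(|x|)\qquad\text{and}\qquad\phi(\zeta)\leq Cc_*\leq c_1 .
\end{equation}
In particular $\zeta<z$ on the support of the source. The comparison principle therefore gives $\zeta\leq z$ everywhere.

\emph{Step 2: Half of the mass is retained.} With $S:=c_1\sigma\theta$, the source supplies the total mass $a_NS$. The flux through $\partial B_1$ points outward, so $\int_{B_1}\zeta(\cdot,t)\leq a_NS$ for all $t$. We claim that
\begin{equation}\label{eq:mass}
\int_{B_1}\zeta(\cdot,0)\geq\tfrac12a_NS .
\end{equation}
Suppose not. The radial function $Z:=\int_{-\theta}^0\phi(\zeta)\dd t$ solves $-\Delta Z=S\eta-\zeta(\cdot,0)$. Thus $-Z'(r)\geq\frac S2r^{1-N}$ for $r\geq R$, and so $Z\geq\frac{c_1}2\sigma\theta\Gamma$ in $B_1\setminus B_R$. In view of \eqref{eq:zup}, at each point of $B_1\setminus B_R$ the inequality $\phi(\zeta)\geq\frac{c_1}4\sigma\Gamma$ then holds for a set of times of measure at least $\frac{c_1}4\theta$. If $c_*\leq\frac{c_1}4$, Fubini's theorem and \eqref{eq:cond} yield
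\[
a_NS\geq\frac1\theta\int_{-\theta}^0\int_{B_1}\zeta\geq\frac{c_1}4\int_{B_1\setminus B_R}\phi^{-1}(c_*\sigma\Gamma)\geq\frac{S}{4c_*}.
\]
This is impossible for $c_*<\frac1{4a_N}$.

\emph{Step 3: From mass to a pointwise bound.} As $|x|^{-1}$ is integrable over $B_1$, \eqref{eq:mass} provides $\rho\in(0,1)$ with $\zeta(\rho,0)\geq c_2\sigma\theta/\rho$. Take $0\leq\varphi\in C_0^\infty(B_\rho\setminus\overline{B_{\rho/4}})$ with $\int\varphi=1$ and $\int|\Delta\varphi|\leq C\rho^{-2}$. Then $\int\zeta(\cdot,0)\varphi\geq c_2\sigma\theta/\rho$. For $t\geq-\frac\theta2$ the source vanishes, so by \eqref{eq:zup}
\[
\Big|\frac{\mathrm d}{\mathrm dt}\int\zeta\varphi\Big|=\Big|\int\phi(\zeta)\Delta\varphi\Big|\leq C\rho^{-2}\sigma\Gamma(\tfrac\rho4)\leq C\sigma\rho^{-N-1}.
\]
For $-c\rho^N\theta\leq t\leq0$ and $|x|\leq\frac\rho4$ we conclude that $z(x,t)\geq\zeta(x,t)\geq\int\zeta(\cdot,t)\varphi\geq\frac{c_2}2\sigma\theta/\rho$.
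\end{bew}

\section{Decay of oscillation for classical solutions}\label{sec4}
\subsection{The cost of halving the oscillation}
The following lemma is the core of the paper.

\begin{lemma}\label{lem:half}
Let $N\geq2$ and $m\geq1$, and let $\Phi$ be regular. Let $u$ be a classical solution of $u_t=\Delta\Phi(u)$ in $\overline{Q_1}$ with values in a compact interval $J$ such that
\[
|J|\leq m,\qquad|\Phi(J)|\leq1,\qquad\Phi'\leq1\ \text{ on }J .
\]
Then $\osc_{Q_r}\Phi(u)\leq\frac12$ for $r=e^{-Ch(m)}$, where $C=C(N)$.
\end{lemma}

\begin{bew}
All constants depend on $N$ only. We may assume that $\min J=0$. Let $\nu:=\nu_0/h(m)$ with a small $\nu_0$ to be fixed below, and let $c_3:=\frac{c_*^2|B_1|}{2N}$. For $k\in J$ define
\[
\Psi(k):=\nu e^{\Phi(0)/\nu}+\int_0^ke^{\Phi(\xi)/\nu}\dd\xi,\qquad\Theta:=\Psi e^{-\Phi/\nu},\qquad\Pi:=\ln\Psi+\frac\Phi\nu,\qquad\theta:=\frac{c_3\Theta}\nu .
\]
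From $0<\Phi'\leq1$ we get $\nu\leq\Theta\leq m+\nu$. The function $\Pi=\ln\Theta+2\Phi/\nu$ is increasing, and
\begin{equation}\label{eq:Pi}
\osc_J\Pi\leq\ln\Big(1+\frac m\nu\Big)+\frac2\nu\leq Ch(m).
\end{equation}
We use the cylinders $\mathcal C(k,\tau):=\{|x|^2\leq\tau/\theta(k)\}\times[-\tau,0]$.\smallskip

\emph{Claim.} Suppose that $u\leq k$ in $\mathcal C(k,\tau)\subset\overline{Q_1}$, and that the mean of $\Phi(u(0,\cdot))$ over $(-\tau,-\frac\tau2)$ is at most $\Phi(k)-\frac14$. Then there is $k'\in J$ such that
\[
\delta:=\Pi(k)-\Pi(k')\geq c\qquad\text{and}\qquad u\leq k'\ \text{ in }\ \mathcal C(k',e^{-C\delta}\tau)\subset\mathcal C(k,\tau).
\]

To prove this, rescale $\mathcal C(k,\tau)$ parabolically to $\overline{B_1}\times[-\theta(k),0]$. We apply Lemma~\ref{lem:gain} with
\[
z:=k-u,\qquad\phi(\xi):=\Phi(k)-\Phi(k-\xi),\qquad\sigma:=\frac{N\nu}{c_*},\qquad\Gamma(R):=\frac{c_*}\sigma,
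\]
and only have to check that $R\leq\frac15$ and the two inequalities in \eqref{eq:cond}. If $N=2$, then $R=e^{-c/\nu}$ and $m\leq e^{\nu_0/\nu}$. If $N\geq3$, then $R^{N-2}\leq C\nu$, whence $mR^2\leq C\nu_0^{2/(N-2)}$. In both cases $mR^2$ and $mR^N/\nu$ tend to zero with $\nu_0$, uniformly in $m$. We fix $\nu_0$ so small that
\[
R\leq\tfrac15,\qquad mR^2\leq c_*c_3\leq c_*\theta(k),\qquad\nu e^{-\frac1{4\nu}}+mR^N\leq\tfrac\nu2 .
\]
Since $c_*\sigma\Gamma(|x|)\geq N\nu\ln\frac1{|x|}$, the set $\{c_*\sigma\Gamma>\phi(\xi)\}$ has measure at least $|B_1|e^{-\phi(\xi)/\nu}$. The hypothesis of the claim forces $\phi(k)\geq\frac14$. By the layer cake formula,
\begin{align*}
\int_{B_1\setminus B_R}\phi^{-1}(c_*\sigma\Gamma)&\geq|B_1|\int_0^k\big(e^{-\phi(\xi)/\nu}-R^N\big)\dd\xi\\
&\geq|B_1|\big(\Theta(k)-\nu e^{-\phi(k)/\nu}-mR^N\big)\geq\frac{|B_1|}2\Theta(k)=\frac{\sigma\theta(k)}{c_*}.
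\end{align*}
So Lemma~\ref{lem:gain} applies. In the original variables it provides $\rho\in(0,1)$ such that
\begin{equation}\label{eq:kprime}
u\leq k':=k-\frac{c_4\Theta(k)}\rho\qquad\text{for }|x|^2\leq\frac{\rho^2\tau}{16\,\theta(k)},\quad-c\rho^N\tau\leq t\leq0 .
\end{equation}
In particular $k'\in J$. Write $\delta=\delta_1+\delta_2$ with $\delta_1:=\ln\frac{\Psi(k)}{\Psi(k')}\geq0$ and $\delta_2:=\frac{\Phi(k)-\Phi(k')}\nu\geq0$. Then
\[
1-e^{-\delta_1}=\frac{\Psi(k)-\Psi(k')}{\Psi(k)}\geq\frac{(k-k')e^{\Phi(k')/\nu}}{\Psi(k)}=\frac{c_4}\rho e^{-\delta_2}.
\]
Therefore $e^\delta\geq1+c_4/\rho$. Moreover, $\theta(k)/\theta(k')=e^{\delta_1-\delta_2}\leq e^\delta$. Thus $\delta\geq\ln(1+c_4)$, and for large $C$ the cylinder $\mathcal C(k',e^{-C\delta}\tau)$ is contained in the one in \eqref{eq:kprime}. The claim is proved.\smallskip

Applied to $-u$ and $\xi\mapsto-\Phi(-\xi)$, the claim has a counterpart for lower bounds, with its own functions $\theta$ and $\Pi$ and its own cylinders. We now keep track of an upper bound $k^+$, a lower bound $k^-$ and a common height $\tau$, each bound being valid in its own cylinder. Both bounds remain valid when $\tau$ is decreased. We start from $k^+=\max J$, $k^-=\min J$ and $\tau=\min\{c_3,1\}$.

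As long as $\Phi(k^+)-\Phi(k^-)>\frac12$, the mean of $\Phi(u(0,\cdot))$ over $(-\tau,-\frac\tau2)$ is at most $\Phi(k^+)-\frac14$ or at least $\Phi(k^-)+\frac14$. So one of the two potentials $\Pi$ can be lowered by some $\delta\geq c$, at the price of replacing $\tau$ by $e^{-C\delta}\tau$. By \eqref{eq:Pi} the sum of all these $\delta$ is at most $Ch(m)$. The process therefore stops, with $\Phi(k^+)-\Phi(k^-)\leq\frac12$ and $\tau\geq e^{-Ch(m)}$. Since $\theta\leq c_3(1+\frac m\nu)\leq e^{Ch(m)}$, both final cylinders contain $Q_r$ for some $r\geq e^{-Ch(m)}$.
\end{bew}

\subsection{Admissible radii}

\begin{lemma}\label{lem:adm}
If $\Phi$ is Lipschitz, then $e^{-CE(\omega)}$ is admissible for $\omega\in(0,\frac12]$, where $C=C(N,I,\Lip\Phi)$.
\end{lemma}

\begin{bew}
Let $u:\overline{Q_1}\to I$ be a classical solution for $\Phi_\eps$, and write $w=\Phi_\eps(u)$ and $L:=1+\Lip\Phi$.

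Let first $N=1$, and let $\zeta$ denote suitable cutoff functions. Testing with $(w-\min w)\zeta^2$ gives $\iint_{Q_{3/4}}w_x^2\leq C$. Testing with $w_t\zeta^2$ and using $u_tw_t\geq w_t^2/L$ then gives
\[
\sup_{-1/4<t\leq0}\int_{B_{1/2}}w_x^2+\iint_{Q_{1/2}}w_t^2\leq C.
\]
For $r\leq\frac12$, the first term bounds the spatial oscillation over $B_r$ by $Cr^{1/2}$. The second bounds the variation of the mean over $B_r$ during $(-r^2,0]$ by $Cr^{1/2}$. Hence $c\omega^2$ is admissible, which suffices by \eqref{eq:Eprop}.

Now let $N\geq2$. Put $\mu:=w(0,0)$ and $s_j:=2^{-j}(1+L|I|)$, and let $n$ be the first index with $s_n\leq\omega$. Define
\[
L_j:=\Lip\big(\Phi|_{J(\mu,2s_j)}\big)+s_j,\qquad m_j:=2m(\mu,2s_j)+|I|,\qquad\mathcal Q_j:=\overline{B_{r_j}}\times[-r_j^2/L_j,0],
\]
where $r_0:=1$ and $r_{j+1}:=e^{-Ch(m_j)}(L_{j+1}/L_j)^{1/2}r_j$ with $C$ from Lemma~\ref{lem:half}. Note that $L_j$ decreases and $L_0\geq1$.

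We show that $\osc_{\mathcal Q_j}w\leq s_j$ for $j\leq n$. This is clear for $j=0$. Assume it for some $j<n$, and let $J:=u(\mathcal Q_j)$. If $\eps$ is small in terms of $\omega$, $L$ and $I$, then the $\eps$-neighborhood of $J$ in $I$ lies in $J(\mu,2s_j)$. Hence $\Phi_\eps'\leq L_j$ on $J$ and $L_j|J|/s_j\leq m_j$. Lemma~\ref{lem:half} applies to $\frac{L_j}{s_j}u(r_jx,r_j^2t/L_j)$ with the nonlinearity $\xi\mapsto\frac1{s_j}\Phi_\eps(s_j\xi/L_j)$, and gives the assertion for $j+1$.

By \eqref{eq:Eprop} we have $\sum_{j<n}h(m_j)\leq C+CE(\omega)$. The ratios $L_{j+1}/L_j$ telescope, and $\frac\omega2\leq L_n\leq L_0\leq C$. So $\mathcal Q_n\supset Q_\varrho$ with $\varrho\geq c\omega^{1/2}e^{-CE(\omega)}$, and the claim follows from $E(\omega)\geq\ln\frac1\omega$.
\end{bew}

\begin{lemma}\label{lem:adm2}
If $\Phi\in C^{0,\gamma}(I)$ with $\gamma\in(0,1]$ and $\gamma\geq1-\frac2N$, then every $\omega\in(0,\frac12]$ has an admissible radius.
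\end{lemma}

\begin{bew}
The case $N=1$ follows from $N=2$ by adding a dummy variable, and for $N\geq3$ we may take $\gamma=1-\frac2N$. It suffices to halve the oscillation finitely often. Dividing $u$ and $\Phi_\eps(u)$ by the current bound for it, we arrive at the setting of Lemma~\ref{lem:half}, with $\Phi'\leq1$ replaced by $|\Phi(\xi)-\Phi(\xi')|\leq L|\xi-\xi'|^\gamma$ on $J$. Here $m$ and $L$ do not depend on $\eps$, and we need some radius $r=r(N,\gamma,m,L)$.

For small $R$ put $\sigma:=c_*/\Gamma(R)$ and $\theta:=mR^2/c_*\leq1$. Whenever the mean value hypothesis of Lemma~\ref{lem:gain} holds for $z=k^+-u$ or $z=u-k^-$ with $k^\pm\in J$, the corresponding $\phi$ satisfies $\phi^{-1}(v)\geq(v/L)^{1/\gamma}$ for $0\leq v\leq\frac14$. With constants depending on $N,\gamma,m,L$, the integral in \eqref{eq:cond} and the product $\sigma\theta$ compare as follows.
\begin{itemize}
\item If $N\geq3$, then $\sigma$ is comparable to $R^{N-2}$. The integral is at least $cR^N\int_{B_{1/2}\setminus B_R}|x|^{-N}\geq cR^N\ln\frac1{2R}$, while $\sigma\theta\leq CR^N$.
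\item If $N=2$, the integral is at least $c(\ln\frac1R)^{-1/\gamma}$, while $\sigma\theta\leq CR^2$.
\end{itemize}
So \eqref{eq:cond} holds for some fixed small $R$.

Suppose that $k^-\leq u\leq k^+$ in $\overline{B_r}\times[-\theta r^2,0]$ and $\Phi(k^+)-\Phi(k^-)>\frac12$. Then Lemma~\ref{lem:gain} applies to $k^+-u$ or to $u-k^-$, and $\rho\geq c\sigma\theta/m$ because $z\leq m$. Thus $k^+-k^-$ can be lowered by $c\sigma\theta$ after shrinking $r$ by a fixed factor. This can happen at most $m/(c\sigma\theta)$ times.
\end{bew}

\section{Restoring drift and source. Proofs of Theorems~\ref{theo:1} and \ref{theo:3}}\label{sec5}
Let $\Phi\in C^{0,\gamma}(I)$ with $\gamma\in(0,1]$. In the next three lemmas $u:Q_1\to I$ is a distributional solution of
\begin{equation}\label{eq:F}
u_t=\Delta w+\nabla\cdot F+f,\qquad w=\Phi(u)\in L^2\big((-1,0);W^{1,2}(B_1)\big),\qquad\mathcal N:=\|F\|_{2q_1,2q_2}+\|f\|_{q_1,q_2}\leq1 .
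\end{equation}
Constants depend on $N,q_1,q_2,I,\gamma$ and the H\"older seminorm of $\Phi$. Passing to $u(\lambda x,\lambda^2t)$ with $\lambda\leq1$ multiplies $\mathcal N$ by at most $\lambda^{N\kappa/2}$. We begin with a standard De Giorgi iteration, in which any polynomial loss is harmless.

\begin{lemma}\label{lem:DG}
There is $C_1>0$ such that for $\omega\in(0,\frac12]$, $k\in\R$ and either sign, the inequality $|\{\pm(w-k)>0\}|\leq\omega^{C_1}$ implies $\pm(w-k)\leq\omega$ a.e.\ in $Q_{1/2}$.
\end{lemma}

\begin{bew}
By symmetry we consider the upper sign. For large $C_1$ the hypothesis forces $k\geq\min\Phi$. Let
\[
k_j:=k+(1-2^{-j})\omega,\quad r_j:=\tfrac12+2^{-j-1},\quad A_j:=Q_{r_j}\cap\{w>k_j\},\quad Z_j:=\|\mathbf 1_{A_j}\|_{q_1',q_2'},
\]
and let $\zeta_j$ be standard cutoff functions between $Q_{r_{j+1}}$ and $Q_{r_j}$. By the H\"older continuity of $\Phi$, the convex function $G_j(\xi):=\int_{\min I}^\xi(\Phi-k_j)_+$ satisfies
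\[
c(w-k_j)_+^{1+1/\gamma}\leq G_j(u)\leq C(w-k_j)_+ .
\]
We test the backward Steklov average of \eqref{eq:F} with the bounded function $(w-k_j)_+\zeta_j^2$ and use that $(u(t)-u(t'))(w(t)-k_j)_+\geq G_j(u(t))-G_j(u(t'))$. In the limit, Young's and H\"older's inequalities give
\[
\esssup_t\int G_j(u)\zeta_j^2+\iint|\nabla(w-k_j)_+|^2\zeta_j^2\leq C\iint_{A_j}\big(4^j+|F|^2+|f|\big)\leq C4^jZ_j .
\]
For $v:=(w-k_{j+1})_+\zeta_j$ the right-hand side of \eqref{eq:emb} is therefore at most $(2^j/\omega)^CZ_j$. The exponents $p_i:=2(1+\kappa)q_i'$ are allowed in \eqref{eq:emb}, and $v\geq2^{-j-2}\omega$ on $A_{j+2}$. We infer that
\[
Z_{j+2}\leq(2^j/\omega)^{C}Z_j^{1+\kappa}.
\]
By induction, $Z_{2i}\leq4^{-Ci/\kappa}Z_0$ provided that $Z_0^\kappa\leq4^{-C/\kappa}\omega^C$. Since $Z_0\leq C|A_0|^{1/\max\{q_1',q_2'\}}$, this holds for large $C_1$. Then $Z_{2i}\to0$, which proves the claim.
\end{bew}

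\begin{lemma}\label{lem:approx}
There are classical solutions $u_\eps:\overline{Q_1}\to I$ of $\partial_tu_\eps=\Delta w_\eps$, $w_\eps=\Phi_\eps(u_\eps)$, such that
\[
\limsup_{\eps\to0}\iint_{Q_1}|w-w_\eps|^{1+1/\gamma}\leq C\mathcal N .
\]
\end{lemma}

\begin{bew}
By \eqref{eq:F} we may take $u$ weakly continuous from $[-1,0]$ to $L^2(B_1)$. Choose smooth $g_\eps:\overline{Q_1}\to\Phi_\eps(I)$ which equal $\Phi_\eps(\xi_0)$ near $t=-1$ and converge to $w$ in $L^2((-1,0);W^{1,2}(B_1))$. Choose smooth $I$-valued initial data which equal $\xi_0$ near $\partial B_1$ and converge to $u(\cdot,-1)$ in $L^2(B_1)$. Let $u_\eps$ be the classical solution with these initial data and with $w_\eps=g_\eps$ on $\partial B_1$. It takes values in $I$ by comparison.

The bounded function $e:=u-u_\eps$ solves
\[
e_t=\Delta(g_\eps-w_\eps)+\nabla\cdot\big(F+\nabla(w-g_\eps)\big)+f ,
\]
and $g_\eps-w_\eps$ vanishes on $\partial B_1$. Let $-\Delta\varphi=e$ in $B_1$ with $\varphi=0$ on $\partial B_1$, so that $|\varphi|+|\nabla\varphi|\leq C$. Testing with $\varphi$, which is justified by Steklov averaging, we obtain
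\[
\frac12\int|\nabla\varphi|^2\,\Big|_{t=-1}^{t=0}+\iint e\,(g_\eps-w_\eps)\leq C\iint\big(|F|+|f|+|\nabla(w-g_\eps)|\big).
\]
As $\eps\to0$, the term at $t=-1$ vanishes, $g_\eps\to w$ in $L^2$, and $w_\eps-\Phi(u_\eps)\to0$ uniformly. It remains to observe that $(u-u_\eps)(\Phi(u)-\Phi(u_\eps))\geq c|\Phi(u)-\Phi(u_\eps)|^{1+1/\gamma}$.
\end{bew}

\begin{lemma}\label{lem:transfer}
If $\varrho$ is admissible for $\omega$, then $\essosc_{Q_r}w\leq6\omega$ for $r=\varrho^C$.
\end{lemma}

\begin{bew}
We rescale by $\lambda:=\varrho^{C_2}$ and keep the notation, so that now $\mathcal N\leq\lambda^{N\kappa/2}$. For small $\eps$, the function $w_\eps$ from Lemma~\ref{lem:approx} differs from $\mu:=w_\eps(0,0)$ by at most $\omega$ in $Q_\varrho$. By Chebyshev's inequality,
\[
\varrho^{-N-2}\,\big|Q_\varrho\cap\{|w-\mu|>2\omega\}\big|\leq C\varrho^{-N-2}\omega^{-1-1/\gamma}\lambda^{N\kappa/2}.
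\]
Since $\varrho\leq\omega\leq\frac12$, this is at most $\omega^{C_1}$ for large $C_2$. After a second rescaling by $\varrho$, Lemma~\ref{lem:DG} shows that $|w-\mu|\leq3\omega$ in the cylinder which originally was $Q_{\lambda\varrho/2}$.
\end{bew}

\begin{proof}[\bfseries Proof of Theorem~\ref{theo:1}:]
Let $F:=au$ and $f:=b(\cdot,\cdot,u)$. By \eqref{eq:ab} there is $r_0>0$ such that, for all $(x_0,t_0)$ in a slightly larger set of the same form as $\Sigma$, the function $u(x_0+r_0x,t_0+r_0^2t)$ satisfies \eqref{eq:F}. By Lemmas~\ref{lem:adm} and \ref{lem:transfer}, the essential oscillation of $w$ over $(x_0,t_0)+Q_r$ is at most $6\omega$ for $r=r_0e^{-CE(\omega)}$. Any two points of $\Sigma$ at parabolic distance at most $\frac r2$ are interior to one such cylinder. This yields a continuous representative, and the estimate follows on replacing $\omega$ by $\frac\omega6$ and using \eqref{eq:Eprop}.
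\end{proof}

\begin{proof}[\bfseries Proof of Theorem~\ref{theo:3}:]
For $\gamma\geq1-\frac2N$ we argue in the same way, with Lemma~\ref{lem:adm2} in place of Lemma~\ref{lem:adm}.

Let $\gamma<1-\frac2N$, so that $N\geq3$ and $k:=\frac{N-2}{2\gamma}>\frac N2$. Put $U(\rho):=(1+\rho^2)^{-k}$. The function $-\frac12\rho U'(\rho)$ is nonnegative and integrable over $\R^N$. Its Newtonian potential $W$ is radial, tends to zero at infinity, and satisfies
\[
\Delta W=\tfrac12\rho U',\qquad0<-W'(\rho)\leq C\min\{\rho^3,\rho^{1-N}\}\quad\text{for }\rho>0.
\]
Define $\Phi:=W\circ U^{-1}$ on $(0,1]$ and $\Phi(0):=0$. Then
\[
0<\Phi'(U)=\frac{W'}{U'}\leq C(1+\rho)^{2k+2-N}\leq CU^{\gamma-1},
\]
so $\Phi$ is strictly increasing and belongs to $C^{0,\gamma}([0,1])$. The function $u:=U(|x|/\sqrt{-t})$ solves $u_t=\Delta\Phi(u)$ for $t<0$. It tends to zero in $L^1(\R^N)$ as $t\nearrow0$, and $\int|\nabla\Phi(u)|^2\dd x=C|t|^{(N-2)/2}$. Its extension by zero to $t\geq0$ is therefore a weak solution. But $\Phi(u)$ equals $W(0)>0$ on the negative time axis and vanishes for $t>0$. As it is continuous for $t\neq0$, it has no representative which is continuous at the origin.
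\end{proof}

\section{A slowly closing hole. Proof of Theorem~\ref{theo:2}}\label{sec6}
Let $\Phi$ be as in Theorem~\ref{theo:2}. After enlarging $K$, \eqref{eq:CP} holds on any given bounded range of levels $s>0$. On such a range,
\begin{equation}\label{eq:beta}
\frac{s\beta'}\beta=\frac1{m_\Phi},\qquad0\leq-\frac{s\beta''}{\beta'}\leq K,\qquad\Big|\frac{sm_\Phi'}{m_\Phi}\Big|\leq K+1 .
\end{equation}
Until the final proof we work under the assumptions of part ii). By convexity, $m_\Phi(s)=1$ is possible only if $\Phi$ is linear on $[0,\beta(s)]$. Hence $1/m_\Phi\leq\vartheta<1$ on $(0,1]$. Setting $\beta(0):=0$ and $P(s):=s/\beta(s)$, we obtain
\begin{equation}\label{eq:slow}
\beta(p)\geq\beta(s)\Big(\frac ps\Big)^\vartheta\qquad\text{and}\qquad P(p)\leq P(s)\Big(\frac ps\Big)^{1-\vartheta}\qquad\text{for }0<p\leq s\leq1 .
\end{equation}

\subsection{The solution and its free boundary}

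\begin{lemma}\label{lem:sol}
There is a radial weak solution $u\in C^0([0,\infty);L^1(B_2))$ of $u_t=\Delta\Phi(u)$ with $u(\cdot,0)=\beta((|x|-1)_+)$ and $0\leq u\leq\beta(1)$, which is nondecreasing in $|x|$ and in $t$. Extended by $\beta(1)$ outside $B_2$, it has the following properties. The function $w=\Phi(u)$ is continuous for $t>0$. For $A\in(0,1]$ and $0\leq t<t'$, the mean $D:=\frac1{t'-t}\int_t^{t'}(A-w)_+$ satisfies
\begin{equation}\label{eq:D}
-(t'-t)\Delta D\leq\big(\beta(A)-u(\cdot,t)\big)_+\quad\text{in }\mathcal D'(\R^N),\qquad\big(A-w(\cdot,t')\big)_+\leq D\leq\big(A-w(\cdot,t)\big)_+ .
\end{equation}
\end{lemma}

\begin{bew}
Take $I=[0,\beta(2)]$ and $\phi_\eps:=\Phi_\eps-\Phi_\eps(0)$. Solve $\partial_tu_\eps=\Delta w_\eps$, $w_\eps=\phi_\eps(u_\eps)$, in $B_2\times(0,\infty)$, with $w_\eps=w_0:=(|x|-1)_+$ on the parabolic boundary. As $w_0$ is subharmonic, comparison gives $w_0\leq w_\eps\leq1$, and comparison with time translates then gives $\partial_tu_\eps\geq0$. So $w_\eps$ is radial and subharmonic, hence nondecreasing in $|x|$. Kato's inequality yields
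\[
\partial_t\big(\phi_\eps^{-1}(A)-u_\eps\big)_+\leq\Delta(A-w_\eps)_+ .
\]
This persists after extension by zero, because $(A-w_\eps)_+$ is nonnegative and vanishes on $\partial B_2$.

By monotonicity a subsequence of $u_\eps$ converges almost everywhere, and the local energy estimate shows that the limit is a weak solution. It is weakly continuous and monotone in time, hence continuous in $L^1$. Continuity of $w$ follows from Theorem~\ref{theo:1} and $w_0\leq w\leq1$. Passing to the limit in Kato's inequality and integrating over $(t,t')$, we obtain the first part of \eqref{eq:D}. The second is the monotonicity in time.
\end{bew}

We follow the hole $\{w=0\}$ through the dyadic radii by setting
\[
R_j:=2^{-j},\qquad T_j:=\sup\{t\geq0:w(R_j,t)=0\},\qquad s_j:=w(2R_j,T_j),\qquad j\geq0 .
\]

\begin{lemma}\label{lem:times}
The sequence $(T_j)$ is increasing and bounded. There are $c_5,c_6>0$, depending only on $N$ and $\vartheta$, such that $s_{j+1}>0$ and
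\[
T_{j+1}-T_j\geq\frac{c_5R_j^2}{P(s_{j+1})},\qquad s_{j+1}\geq c_6\,w(16R_j,T_j)\qquad\text{for all }j\geq0.
\]
\end{lemma}

\begin{bew}
Suppose that $w(r,t)\geq A>0$ and $w(0,t')=0$ with $t<t'$. In \eqref{eq:D} we then have $D(0)=A$, $D(r)=0$ and $-(t'-t)\Delta D\leq\beta(A)$. The maximum principle in $B_r$ gives
\begin{equation}\label{eq:close}
t'-t\leq\frac{r^2}{2NP(A)} .
\end{equation}
The choice $r=2$, $t=0$, $A=1$ shows that the nondecreasing sequence $(T_j)$ is bounded.

Up to time $T_j$ we have $w=0$ in $B_{R_j}$, so that $u_t=0$ and hence $u=0$ there. Let $t>T_{j+1}$, $\tau:=t-T_j$ and $s:=w(R_j,t)>0$, and let $W$ be the mean of $w$ over $(T_j,t)$. In $B_{R_j}$ we have $W\leq s$ and, by \eqref{eq:slow},
\[
\tau\Delta W=u(\cdot,t)\geq\beta(W)\geq\beta(s)(W/s)^\vartheta .
\]
Fix $x_1$ with $|x_1|=R_{j+1}$, and put $\overline W:=s(|x-x_1|/R_{j+1})^{2/(1-\vartheta)}$. If $\tau P(s)\leq c_5R_j^2$ with $c_5$ small, then $\tau\Delta\overline W\leq\beta(s)(\overline W/s)^\vartheta$. Comparison in $B_{R_{j+1}}(x_1)$ would then give $W(x_1)=0$, contradicting $t>T_{j+1}$. Hence $\tau P(s)>c_5R_j^2$. As $P(s)\leq P(1)$, this shows $T_{j+1}>T_j$. Letting $t\searrow T_{j+1}$, we obtain $s_{j+1}>0$ and the first inequality.

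Combined with \eqref{eq:close} for $r=16R_j$ and $A=w(16R_j,T_j)$, it yields $P(s_{j+1})\geq cP(A)$. Now \eqref{eq:slow} gives the second inequality.
\end{bew}

\subsection{The level surrounding the hole}
For $0<\lambda<Y$ we introduce the harmonic profiles
\[
\Gamma_Y(\rho):=\Big(\int_\rho^Yr^{1-N}\dd r\Big)_+,\qquad\psi_\lambda^Y(\rho):=\frac{\Gamma_Y(\rho)}{\Gamma_Y(\lambda)} .
\]
We will choose first a small $\epsilon_0>0$ and then a large $m_*$. With a level $A_j\in(0,1]$ we associate $m_j:=\max\{m_\Phi(A_j),m_*\}$ and
\[
Y_j:=\epsilon_0m_j^{1/2},\quad\ell_j:=1\quad\text{if }N\geq3,\qquad\qquad Y_j:=m_j^{1/4},\quad\ell_j:=\ln Y_j\quad\text{if }N=2 .
\]
We require $m_*$ to be so large that $Y_j\geq64$. Then $\Gamma_{Y_j}(\lambda)$ is comparable to $\ell_j$ for $\lambda\in[2,8]$, with constants depending on $N$ only. So there is $c_7=c_7(N,\vartheta)\in(0,\frac14]$ with
\begin{equation}\label{eq:c7}
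c_6\big(1-\psi_8^{Y_j}(16)\big)\geq2c_7/\ell_j .
\end{equation}
Starting from $A_0:=1$, we define
\[
A_{j+1}:=\begin{cases}2c_7A_j/\ell_j&\text{if }m_\Phi(A_j)\leq m_*\quad\text{(Case 1)},\\[2pt] A_j\big(1-\psi_4^{Y_j}(Y_j/4)\big)&\text{if }m_\Phi(A_j)>m_*\quad\text{(Case 2)}.\end{cases}
\]
The number $\psi_4^{Y_j}(Y_j/4)$ is comparable to $Y_j^{2-N}/\ell_j$. Taking $m_*$ large and using \eqref{eq:beta}, we therefore have
\begin{equation}\label{eq:case2}
\frac{c}{h(m_j)}\leq\ln\frac{A_j}{A_{j+1}}\leq\frac C{h(m_j)}\quad\text{and}\quad\frac{m_j}2\leq m_\Phi\leq2m_j\ \text{ on }[A_{j+1},A_j]\qquad\text{in Case 2},
\end{equation}
with constants depending on $N$ and $\epsilon_0$. In particular, $2^{-1/2}\leq Y_{j+1}/Y_j\leq2^{1/2}$ in Case 2, and $\ell_{j+1}\geq\frac12\ell_j$ in both cases.

\begin{lemma}\label{lem:ind}
If $\epsilon_0$ is small and $m_*$ is large, then for all $j\geq0$,
\begin{equation}\label{eq:ind}
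s_j\geq\frac{c_7A_j}{\ell_j}\qquad\text{and}\qquad w(\rho R_j,T_j)\geq A_j\big(1-\psi_8^{Y_j}(\rho)\big)\quad\text{for }\rho\geq8 .
\end{equation}
\end{lemma}

\begin{bew}
For $j=0$ this holds because $w=1$ outside $B_2$. Assume \eqref{eq:ind} for some $j$. Lemma~\ref{lem:times} and \eqref{eq:c7} give $s_{j+1}\geq2c_7A_j/\ell_j$, which implies the first inequality for $j+1$. If $s_{j+1}\geq A_{j+1}$, the second one follows from radial monotonicity. This settles Case 1, and in Case 2 it allows us to assume $s_{j+1}<A_j$.

We drop the index $j$ from $A,Y,\ell,m$ and write $\psi_\lambda:=\psi_\lambda^Y$. By Lemma~\ref{lem:times}, $T_{j+1}-T_j\geq c_5R_j^2/P(A)$. Let $D$ be the mean in \eqref{eq:D} over $(T_j,T_{j+1})$, and let $d(\rho):=D(\rho R_j)/A$. Then $d\leq1$, and $d=0$ for $\rho\geq Y$. For $|x|=\rho R_j$ with $\rho\geq2$ we have $w(x,T_j)\geq c_7A/\ell$. Thus, by the concavity of $\beta$, \eqref{eq:beta} and \eqref{eq:ind},
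\[
\big(\beta(A)-u(x,T_j)\big)_+\leq\beta'\Big(\frac{c_7A}\ell\Big)\,A\,\psi_8(\rho)\leq C\ell^K\beta'(A)\,A\,\psi_2(\rho).
\]
Here and in the rest of this proof, the constants are independent of $\epsilon_0$ and $m_*$. As $\beta'(A)P(A)=\frac1m$, \eqref{eq:D} becomes
\[
-\Delta d\leq C\ell^Km^{-1}\psi_2\qquad\text{for }2<\rho<Y .
\]
Let $-\Delta g=\psi_2$ in $B_Y$ with $g=0$ on $\partial B_Y$. Since $\int_0^Y\Gamma_Y(r)r^{N-1}\dd r=\frac{Y^2}{2N}$, we have $0\leq-\rho^{N-1}g'(\rho)\leq\frac{Y^2}{2N\Gamma_Y(2)}$, and so $0\leq g\leq\frac{Y^2}{2N}\psi_2$. The maximum principle in the annulus now gives
\[
d\leq\big(1+C\ell^KY^2m^{-1}\big)\psi_2\qquad\text{for }\rho\geq2.
\]
On the other hand, $\psi_4=\frac{\Gamma_Y(2)}{\Gamma_Y(4)}\psi_2\geq(1+\frac c\ell)\psi_2$. The quantity $\ell^{K+1}Y^2/m$ equals $\epsilon_0^2$ if $N\geq3$, and tends to zero as $m\to\infty$ if $N=2$. With suitable $\epsilon_0$ and $m_*$ we therefore obtain $d\leq\psi_4$. In terms of $R_{j+1}=\frac12R_j$, this and \eqref{eq:D} give
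\[
w(\rho R_{j+1},T_{j+1})\geq A\big(1-\psi_8^{2Y}(\rho)\big)\qquad\text{for }\rho\geq8 .
\]
The right-hand side is nondecreasing, vanishes at $\rho=8$, is harmonic for $8<\rho<2Y$, and equals $A_{j+1}$ at $\rho=\frac Y2$. Since $\frac Y2\leq Y_{j+1}\leq2Y$, it dominates $A_{j+1}(1-\psi_8^{Y_{j+1}})$.
\end{bew}

\begin{proof}[\bfseries Proof of Theorem~\ref{theo:2}:]
i) Let $I=[0,M]$ contain the range of $u$, and let $s\leq1$. Only $\mu\leq\Phi(M)+1$ matters, so \eqref{eq:beta} is available at all levels which occur. If $\mu\geq2s$, then
\[
m(\mu,s)\leq1+2\,\frac{\beta'(\mu-s)}{\beta'(\mu+s)}\leq1+2\cdot3^K .
\]
If $\mu<2s$, then $J(\mu,s)\subset[0,\beta(3s)]$, whence $m(\mu,s)\leq1+3m_\Phi(3s)\leq Cm_\Phi(s)$. Thus $E\leq CE_\Phi$, and Theorem~\ref{theo:1} applies.

ii) Take the solution from Lemma~\ref{lem:sol} and $t_0:=\lim T_j\in(0,\infty)$. By continuity, $w(0,t_0)=0$. Lemma~\ref{lem:ind} gives $w(x,t_0)\geq A_j$ for $|x|\geq Y_jR_j$.

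In Case 1 the ratio $A_{j+1}/A_j$ is a fixed number in $(0,\frac12]$. By \eqref{eq:beta}, we then have $m_\Phi\leq C$ on $[A_{j+1},A_j]$ and $Y_{j+1}\leq C$. In Case 2 we have $Y_{j+1}\leq\sqrt2\,Y_j$. Hence $Y_jR_j\leq C2^{-j/2}$. Together with \eqref{eq:case2}, the same facts show that $A_j\to0$ and that in both cases
\[
E_\Phi(A_{j+1})-E_\Phi(A_j)=\int_{A_{j+1}}^{A_j}h\big(m_\Phi(s)\big)\frac{\dd s}s\leq C .
\]
Given $\omega$, choose $j$ with $A_{j+1}<\omega\leq A_j$. Then $E_\Phi(\omega)\leq C(j+1)$, and so $Y_jR_j\leq Ce^{-cE_\Phi(\omega)}$.

iii) Sufficiency follows from i). Conversely, suppose that the function $w$ from ii) is H\"older continuous near $(0,t_0)$ with exponent $\alpha$. Then $\omega\leq Ce^{-c\alpha E_\Phi(\omega)}$ for small $\omega$, which is \eqref{eq:iff}.
\end{proof}

\end{document}
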